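\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Uniqueness and the TAP Equations up to the de Almeida--Thouless Line for the Spread-Out Edwards--Anderson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ising spin glass of finite range $W$ on $\ZZ^d$ in a centered Gaussian field. At every point strictly on the stable side of the de Almeida--Thouless line, and for every sufficiently large fixed $W$, we prove that the infinite volume Gibbs state is almost surely unique. Its correlations decay at least stretched exponentially, its spin glass susceptibility is bounded uniformly in $W$, and it satisfies the hierarchical TAP equations with mean square error $O(W^{-d})$. On the unstable side, the susceptibility is at least of order $W^d$. The main step is a contraction estimate for correlations that has the de Almeida--Thouless constant as its rate and holds after conditioning on an arbitrary set of spins.
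\end{abstract}

\section{Introduction}

Let $d\geq1$, and let $f:\mathbb{R}^d\to[0,\infty)$ be a non-zero, continuous, positive definite function supported in $[-1,1]^d$, for instance $f(x)=\prod_a(1-|x_a|)_+$. For $W\in\mathbb{N}$, set $S_{ij}=f((i-j)/W)/\sum_{k\in\ZZ^d}f(k/W)$. The spread-out, or Kac, version of the Edwards--Anderson model \cite{EA} has spins $\sigma_i\in\{-1,1\}$ and Hamiltonian
\begin{equation}\label{eq:H}
H(\sigma)=\sum_{\{i,j\}}g_{ij}\sigma_i\sigma_j+\sum_i h_i\sigma_i .
\end{equation}
The couplings $g_{ij}$, $i\neq j$, and the fields $h_i$ are independent centered Gaussians of variances $tS_{ij}$ and $v$, where $t=\beta^2>0$ and $v>0$. We put $g_{ii}=0$. The model is considered both on $\ZZ^d$ and on the tori $\Lambda=(\ZZ/LW\ZZ)^d$, $L\geq 3$. On a torus, $\mu\propto e^{H}$ is the Gibbs measure, and
\[
m_i=\mu(\sigma_i),\qquad m_{ij}=\mu(\sigma_i\sigma_j)-m_im_j,\qquad \chi=\sum_j\E\, m_{0j}^2
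\]
are the magnetizations, the two point functions and the spin glass susceptibility.

The mean field counterpart of \eqref{eq:H} is the Sherrington--Kirkpatrick (SK) model. Let $Z$ be a standard Gaussian, let $q$ be the unique solution in $[0,1]$ of the first equation in
\begin{equation}\label{eq:AT}
q=\E\tanh^2\big(\sqrt{v+tq}\,Z\big),\qquad \alpha=t\,\E\sech^4\big(\sqrt{v+tq}\,Z\big),
\end{equation}
and define $\alpha$ by the second. According to de Almeida and Thouless \cite{AT}, the high temperature phase of the SK model ends on the line $\alpha=1$ (the AT line). At the level of the Parisi measure, this was proved by Chen \cite{Chen} for a centered Gaussian field and by Lopatto \cite{Lop} for a constant field. Kusuoka and Nakajima \cite{KN} obtained optimal overlap concentration in the latter case. The high temperature phase is described by the equations of Thouless, Anderson and Palmer (TAP) \cite{TAP}. Adhikari, Brennecke, von Soosten and Yau \cite{ABSY} derived them for $t<\log 2$ from a recursion for two point functions with some spins held fixed. Following \cite{MPV}, they also explained why the true rate of such a recursion should be $\alpha$.

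Much less is known about the meaning of the AT line in finite dimensions. Franz and Toninelli \cite{FT1,FT2} showed that the free energy and local overlaps approach their mean field values as $W\to\infty$, and Hachem \cite{Hac} adapted \cite{ABSY} to sparse variance profiles at high temperature. For the nearest neighbor model in a Gaussian field with $\alpha>1$, it is shown in \cite{Loc} that replica symmetry is broken locally as $d\to\infty$ and that the susceptibility grows faster than any power of $d$. Limit theorems of this kind do not decide whether a system of fixed range has one Gibbs state or many. The classical uniqueness criteria \cite{BD,BM} depend on the absolute values $|g_{ij}|$ and require $t\to0$ as $W\to\infty$. The expansions of Fr\"ohlich and Zegarli\'nski \cite{FZ} use the cancellations between the couplings, but need $t$ to be small.

Our main result shows that the entire region $\alpha<1$ is a genuine high temperature phase of the finite range model.

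\begin{theorem}\label{thm:main}
Let $d\geq1$, and let $t,v>0$ satisfy $\alpha<1$. There exist $W_0,C,\gamma>0$ such that the following holds for all $W\geq W_0$. Almost surely, the model \eqref{eq:H} has exactly one Gibbs state on $\ZZ^d$. In this state, and on every torus,
\begin{equation}\label{eq:decay}
\E\, m_{ij}^2\leq \frac{C}{W^d}\exp\Big(-\big(|i-j|_\infty/W\big)^{\gamma}\Big)\qquad\text{for all } i\neq j.
\end{equation}
In particular, $\chi$ is bounded uniformly in $W$ and in the volume.
\end{theorem}

Uniqueness is meant among all solutions of the Dobrushin--Lanford--Ruelle equations, so boundary conditions that depend on the disorder are included. As a consequence of the proof, the hierarchical TAP equations of \cite{ABSY} hold in infinite volume and up to the AT line. We denote by $m_j^{(i)}$ the magnetizations after the site $i$ has been removed.

\begin{cor}\label{cor:TAP}
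Under the assumptions of Theorem \ref{thm:main}, on $\ZZ^d$ and on every torus,
\[
\E\Big[m_i-\tanh\Big(h_i+\sum_{j\neq i}g_{ij}m_j^{(i)}\Big)\Big]^2\leq \frac{C}{W^d}.
\]
\end{cor}

The bound on $\chi$ fails as soon as the line is crossed. This direction is much easier, and is close in spirit to \cite{FT2,Loc}.

\begin{prop}\label{prop:unstable}
If $\alpha>1$, there is $c>0$ such that $\chi\geq cW^d$ on every torus, for all large $W$.
\end{prop}

\begin{remark}
Proposition \ref{prop:unstable} does not say that $\chi=\infty$ at fixed $W$. Whether a spin glass phase survives in a field in finite dimensions is disputed \cite{FH}, and we do not settle this. Theorem \ref{thm:main} shows that, for large range, such a phase can only lie in the region $\alpha\geq1$. Our proof uses that the field is a centered Gaussian and does not cover a constant field. We expect \eqref{eq:decay} to hold with exponential decay.
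\end{remark}

Let us describe the argument. We measure the influence of a set of spins on $\sigma_i$ after an arbitrary further set $A$ has been revealed, and we maximize over $A$. A cavity expansion bounds this influence by $\alpha$ times the influence on the neighbors of $i$, plus the influence on products of two or more neighbors. The difficulty is that the latter terms must be small \emph{relative} to the main term. This is where the maximum over $A$ helps. By the chain rule, the information carried by $J$ spins grows at most linearly in $J$, whereas products would contribute quadratically (Lemma \ref{lm:higher}). The expansion requires that overlaps concentrate for every $A$, with an exponentially small failure probability. We deduce this from Chen's theorem with the help of a Lipschitz version of Bolthausen's iteration \cite{Bol,CT}. The result is decay of correlations down to a small but positive error, caused by rare regions. A multiscale argument removes this error, and an entropy argument then handles arbitrary boundary conditions.

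Several ingredients are borrowed. Closing a recursion by enlarging the set of fixed spins is the idea of \cite{ABSY}, and maximizing over conditionings is familiar from spectral independence \cite{ALO}. The gauge transformation is classical \cite{Nis}, and we claim no novelty for the convexity that it reveals. The pinning lemma is from \cite{Mon,RT}. The passage from one scale to all scales is in the tradition of \cite{DS,BM}, although it starts from an averaged rather than a worst case estimate.

Section \ref{sec:notation} fixes notation and states the overlap concentration. Section \ref{sec:corr} proves the contraction estimate, and Section \ref{sec:scales} extends the decay to all distances. Theorem \ref{thm:main} and Corollary \ref{cor:TAP} are proved in Section \ref{sec:main}. Section \ref{sec:conc}, which does not use Sections \ref{sec:corr} to \ref{sec:main}, proves the overlap concentration and Proposition \ref{prop:unstable}.

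\section{Notation and Preliminaries}\label{sec:notation}

We work on a torus unless stated otherwise. Set $M=W^d$ and $\dist(i,j)=|i-j|_\infty/W$. Then $S_{ij}\leq C/M$, and $S_{ij}=0$ if $\dist(i,j)\geq1$. We divide $\Lambda$ into cubes of side $W$, called cells. The constants $c,C>0$ may depend on $d,f,t,v$ and on accuracy parameters that have been fixed, but not on $W$, $L$, sites or sets of sites. Throughout, $W$ is large. For $b,b'\in\mathbb{R}^\Lambda$, let
\[
(b,b')_i=\sum_jS_{ij}b_jb_j',\qquad |b|_i^2=(b,b)_i,\qquad Y_i(b)=h_i+g_i\cdot b=h_i+\sum_j g_{ij}b_j.
\]
We call $(h_i,g_i)$ the $i$-th row and write $\E_i$ for the expectation over it. If $b_i=0$, then $\E_iY_i(b)Y_i(b')=v+t(b,b')_i$.

Let $\PP$ be the joint law of the disorder and a sample $\sigma$ from $\mu$. For $A\subset\Lambda$, let $\mu_A$ be $\mu$ conditioned on the sampled values $\sigma_A$, and let $m^A$ be its mean. A superscript $(D)$ refers to the system from which the sites in $D$ have been removed, and vectors are then extended by zero on $D$. If $\pi$ is a probability measure on spins with mean $m$, we set
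\[
\cV_i(\pi)=\pi^{\otimes2}\big[(\sigma^1-m,\sigma^2-m)_i^2\big]=\sum_{j,k}S_{ij}S_{ik}\operatorname{Cov}_\pi(\sigma_j,\sigma_k)^2 .
\]
For independent copies $\xi^1,\xi^2$ of a random vector in a Euclidean space, the operator norm is bounded by the Hilbert--Schmidt norm in the form
\begin{equation}\label{eq:HS}
\E(b,\xi^1)^2\leq|b|^2\big[\E(\xi^1,\xi^2)^2\big]^{1/2}.
\end{equation}

Write $H=H_\omega=\sum_e\kappa_e\omega_e\sigma_e$, where $e$ runs over sites and interacting pairs, $\sigma_e=\prod_{i\in e}\sigma_i$, and the $\omega_e$ are standard Gaussians. Let $\tilde\omega_e=\omega_e\sigma_e$. A function $\Phi(\omega,\sigma)$ is gauge invariant if $\Phi(\omega,\sigma)=\Phi(\tilde\omega,\mathbf 1)$. The partition function is gauge invariant, so the law $\nu$ of $\tilde\omega$ under $\PP$ is
\begin{equation}\label{eq:nu}
\nu(d\omega)\propto\exp\Big(-\frac12|\omega|^2+H_\omega(\mathbf 1)-\log\sum_\tau e^{H_\omega(\tau)}\Big)d\omega .
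\end{equation}
The logarithm of the sum is convex in $\omega$. Hence $\nu$ and its marginals are more log-concave than the standard Gaussian, and they have the following standard properties \cite{BGL}. A $\lambda$-Lipschitz function deviates from its mean by more than $s$ with probability at most $2e^{-s^2/2\lambda^2}$. The distance to a set of measure at least $1/2$ exceeds $s$ with probability at most $e^{-s^2/2}$. Finally, any law $\nu'$ can be coupled with $\nu$ so that
\begin{equation}\label{eq:T2}
\E|\omega'-\omega|^2\leq2\KL(\nu'|\nu),
\end{equation}
where $\KL$ is the relative entropy. The same statements hold in a box with free boundary conditions.

All our cavity computations rest on one expansion.

\begin{lemma}\label{lm:wick}
Let $i\in D$, let $\rho$ be a signed measure on $\{-1,1\}^{\Lambda\setminus D}$, and let $m\in[-1,1]^{\Lambda\setminus D}$, both independent of the $i$-th row. Set $\xi=\sigma-m$, $z=t(|\sigma|_i^2-|m|_i^2)/2$ and $a_n=\rho^{\otimes2}[(\xi^1,\xi^2)_i^n]\geq0$. Then
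\[
\rho\big(e^{\pm Y_i(\sigma)}\big)=e^{z\pm Y_i(m)}\Big(\rho(1)\pm g_i\cdot\rho(\xi)-t(m,\rho(\xi))_i+r_\pm\Big),
\qquad (\E_i r_\pm^4)^{1/2}\leq\cR:=\sum_{n\geq2}\frac{C^na_n}{\sqrt{n!}} .
\]
If $\rho$ is a probability measure with mean $m$, then $\rho(\xi)=0$ and $\cR\leq C\cV_i(\rho)$.
\end{lemma}

\begin{proof}
The number $z$ does not depend on $\sigma$, and $t|\xi|_i^2/2=z-t(m,\xi)_i$. In terms of Wick powers,
\[
e^{\pm g_i\cdot\xi}=e^z\sum_{k,l\geq0}\frac{(\pm1)^k(-t)^l}{k!\,l!}(m,\xi)_i^l:\!(g_i\cdot\xi)^k\!: .
\]
The $\rho$-integral of $(m,\xi)_i^l:\!(g_i\cdot\xi)^k\!:$ lies in the $k$-th Wiener chaos. Its second moment is at most $k!\,t^ka_{k+l}$, because $|m|_i\leq1$ and $a_n$ is the squared norm of $\rho(\xi^{\otimes n})$. By hypercontractivity, the terms with $k+l\geq2$ have total $L^4$ norm at most $\sum_{n\geq2}C^n\sqrt{a_n/n!}$. The Cauchy--Schwarz inequality gives the bound on $r_\pm$. In the last case, $a_n\leq4^{n-2}\cV_i(\rho)$.
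\end{proof}

The following input is proved in Section \ref{sec:conc}.

\begin{prop}\label{prop:conc}
Let $\alpha<1$ and $\eps>0$. There are $\ell,c>0$ with the following property. For every site $i$ and set $A$ there is a number $p\geq q-\eps$, equal to $q$ if $A=\emptyset$, such that
\[
\E^{(D)}\,\mu^{(D)}_{A_1}\otimes\mu^{(D)}_{A_2}\Big(\big|(\sigma^1,\sigma^2)_i-p\big|>\eps\Big)\leq e^{-cM}
\]
whenever $|D|\leq2M^{1/4}$, $A\subset A_1,A_2\subset\Lambda\setminus D$, and each of $A_1\setminus A$, $A_2\setminus A$ has at most one site within distance $\ell$ of $i$.
\end{prop}

\section{Bounds on Correlation Functions}\label{sec:corr}

In this section and the next two, $\alpha<1$. We first show that the terms collected in $\cR$ are controlled by relative entropy, with a gain.

\begin{lemma}\label{lm:higher}
Let $\pi,\pi'$ be probability measures on spins, $m$ the mean of $\pi$, $\xi=\sigma-m$ and $\bar\pi=(\pi+\pi')/2$. Suppose that $\bar\pi^{\otimes2}[(\xi^1,\xi^2)_i^2]\leq J^{-4}$ for an integer $J\geq 1$. Let $n\geq2$, and let $U$ consist of $nJ$ independent sites with law $(S_{ij})_j$. Then the coefficient $a_n$ of $\rho=\pi'-\pi$ satisfies
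\[
a_n\leq 8\cdot4^nJ^{-2}\,\E_U\KL\big(\pi'|_U\,\big|\,\pi|_U\big).
\]
\end{lemma}

\begin{proof}
Arrange $U$ into sites $j_1,\dots,j_J$ and $(n-1)$-tuples $B_1,\dots,B_J$. Write $\xi_B$ for the product of $\xi$ over $B$, and set
\[
c(j,B)=\rho(\xi_j\xi_B),\qquad P=J^{-2}\sum_{k,l\leq J}c(j_k,B_l)\,\xi_{j_k}\xi_{B_l}.
\]
Then $\E_U\rho(P)=\E_U\,c(j_1,B_1)^2=a_n$. We expand $\E_U\bar\pi(P^2)$ as a sum over $k,l,k',l'$. The terms with $(k,l)=(k',l')$ contribute at most $4^nJ^{-2}a_n$ in total. If $k\neq k'$, we average over $j_k,j_{k'}$ and apply \eqref{eq:HS} to $\xi$. If $k=k'$ and $l\neq l'$, we average over $B_l,B_{l'}$ and apply \eqref{eq:HS} to $\xi^{\otimes(n-1)}$. Since $|\xi_j|\leq2$, each of these terms is at most $J^{-4}\cdot4^nJ^{-2}a_n$. Thus $\E_U\bar\pi(P^2)\leq2\cdot4^nJ^{-2}a_n$.

For probability vectors $x,y$ we have $\sum(x-y)^2/(x+y)\leq2\sum(\sqrt x-\sqrt y)^2\leq2\KL(x|y)$. As $P$ depends only on $\sigma_U$, it follows that $\rho(P)^2\leq4\KL(\pi'|_U\,|\,\pi|_U)\,\bar\pi(P^2)$. Therefore $a_n^2\leq4\,\E_U\KL\cdot\,\E_U\bar\pi(P^2)$, which proves the claim.
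\end{proof}

Fix a set $F$. For $D$ disjoint from $F$ and $i\notin D$, define
\[
X_i^{(D)}=\max_A\E^{(D)}\big(m_i^{A\cup F,(D)}-m_i^{A,(D)}\big)^2,\qquad
I_i^{(D)}=\max_A I^{(D)}(\sigma_i;\sigma_F\,|\,\omega,\sigma_A).
\]
Here $A\subset\Lambda\setminus D$, and $I^{(D)}(\cdot\,;\cdot\,|\,\cdot)$ is the conditional mutual information under $\PP^{(D)}$. Both quantities are at most one. We set them to zero for $i\in D$.

\begin{lemma}\label{lm:contraction}
Let $\theta=(1+\alpha)/2$. There are $\lambda,\ell,c>0$ such that $u_i^{(D)}=X_i^{(D)}+\lambda I_i^{(D)}$ satisfies
\[
u_i^{(D)}\leq\theta\sum_jS_{ij}\,u_j^{(D\cup\{i\})}+e^{-cM},
\]
provided that $|D|+1\leq2M^{1/4}$, $i\notin F$, and $F$ has at most one site within distance $\ell$ of $i$.
\end{lemma}

\begin{proof}
Fix $A$. We may assume that $i\notin A\cup D$. Put $D'=D\cup\{i\}$, and let $\pi^0,\pi,\pi'$ be the measures $\mu^{(D')},\mu_A^{(D')},\mu_{A\cup F}^{(D')}$, with means $m^0,m,m'$. Under $\E'=\E^{(D')}$ they are independent of the $i$-th row. Abbreviate $Y=Y_i(\sigma)$, $\rho=\pi'-\pi$, $w=m'-m$, and
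\[
K_0=\pi^0(\cosh Y),\quad K=\pi(\cosh Y),\quad K'=\pi'(\cosh Y),\quad s=\pi(\sinh Y)/K .
\]
Note that $K_0,K,K'\geq1$. Restoring the site $i$ multiplies the law of $(\omega,\sigma_{A\cup F})$ by $K'/K_0$. The two conditional magnetizations at $i$ are $s$ and $s+T/K'$, where $T=\rho(\sinh Y-s\cosh Y)$. Relative entropy is bounded by the $\chi^2$-divergence, and $1-s^2=\pi(e^Y)\pi(e^{-Y})/K^2\geq K^{-2}$. Hence, for any event $\mathcal G$ of the cavity system, the quantities maximized in $X_i^{(D)}$ and $I_i^{(D)}$ are bounded by
\begin{equation}\label{eq:two}
\E'\,\mathbf 1_{\mathcal G}\,\E_i\frac{T^2}{K_0K'}+C\PP^{(D')}(\mathcal G^c)
\qquad\text{and}\qquad
\E'\,\mathbf 1_{\mathcal G}\,\E_i K^2T^2+C\PP^{(D')}(\mathcal G^c),
\end{equation}
respectively. With $y=Y_i(m)$, Lemma \ref{lm:wick} gives
\begin{equation}\label{eq:T}
e^{-z}T=(\cosh y-s\sinh y)\,g_i\cdot w-t(\sinh y-s\cosh y)(m,w)_i+O\big(e^{|y|}(|r_+|+|r_-|)\big).
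\end{equation}
All moments of $e^{|y|}$ and $K$ are bounded, so H\"older's inequality yields
\begin{equation}\label{eq:crude}
\E_iK^2T^2\leq C_0\big(|w|_i^2+\cR\big),\qquad C_0=C_0(t,v).
\end{equation}

Let $\bar\pi=(\pi+\pi')/2$, take $p$ from Proposition \ref{prop:conc} with accuracy $\eps$, and set
\[
\mathcal G=\Big\{\bar\pi^{\otimes2}\big[((\sigma^1,\sigma^2)_i-p)^2\big]\leq2\eps^2,\quad(\pi^0)^{\otimes2}\big[((\sigma^1,\sigma^2)_i-q)^2\big]\leq2\eps^2\Big\}.
\]
Then $\PP^{(D')}(\mathcal G^c)\leq e^{-cM}$. The quantities $(m,\sigma)_i$ and $|m|_i^2$ are averages of overlaps. On $\mathcal G$ we therefore have
\[
\bar\pi^{\otimes2}[(\xi^1,\xi^2)_i^2]+\cV_i(\pi^0)+|w|_i^4\leq C\eps^2,\qquad |m|_i^2\geq q-C\eps,\qquad \big||m^0|_i^2-q\big|\leq C\eps .
\]
Put $y_0=Y_i(m^0)$ and apply Lemma \ref{lm:wick} to $\pi$, $\pi'$ and $\pi^0$. It shows that
\[
s-\tanh y,\qquad K'-e^z\cosh y,\qquad K_0-e^{t(1-q)/2}\cosh y_0
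\]
tend to zero in $\E_i$-probability as $\eps\to0$ and $W\to\infty$, uniformly on $\mathcal G$. The coefficients in \eqref{eq:T} are dominated by $Ce^{|y|}$, and $1/(K_0K')\leq1$, so the errors made in replacing them tend to zero in every $L^k$. The coefficient of $(m,w)_i$ vanishes at $s=\tanh y$, and that of $g_i\cdot w$ equals $\sech y$. Consequently, for any $\eps_0>0$, and for small $\eps$ and large $W$,
\[
\E_i\frac{T^2}{K_0K'}\leq(1+\eps_0)\,\E_i\frac{(g_i\cdot w)^2}{\cosh^3y\,\cosh y_0}+\eps_0|w|_i^2+C_{\eps_0}\cR\qquad\text{on }\mathcal G.
\]
Here we used $z\leq t(1-q)/2+C\eps$. The weight $\sech^3y\,\sech y_0$ is an even log-concave function of the row. By the Brascamp--Lieb variance inequality \cite{BL} and H\"older's inequality, the expectation on the right is at most
\[
t|w|_i^2\,\E_i\sech^3y\,\sech y_0\leq t|w|_i^2\,(\E_i\sech^4y)^{3/4}(\E_i\sech^4y_0)^{1/4}\leq(\alpha+C\eps)|w|_i^2 .
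\]
The last step holds because $y,y_0$ are centered with variances at least $v+tq-C\eps$. Choosing $\eps_0$ small, we obtain for all sufficiently small $\eps$
\begin{equation}\label{eq:sharp}
\E_i\frac{T^2}{K_0K'}\leq\Big(\alpha+\frac{1-\alpha}4\Big)|w|_i^2+C_1\cR\qquad\text{on }\mathcal G,
\end{equation}
with $C_1$ independent of $\eps$.

By definition, $\E'|w|_i^2\leq\sum_jS_{ij}X_j^{(D')}$. Given $J$, take $\eps$ so small that Lemma \ref{lm:higher} applies on $\mathcal G$. The chain rule gives
\[
\E_U\E'\KL\big(\pi'|_U\,\big|\,\pi|_U\big)=\E_U I^{(D')}(\sigma_U;\sigma_F\,|\,\omega,\sigma_A)\leq nJ\sum_jS_{ij}I_j^{(D')},
\]
since the sites of $U$ that were revealed earlier can be added to $A$. Summing over $n$, we find $\E'\mathbf 1_{\mathcal G}\cR\leq C_2J^{-1}\sum_jS_{ij}I_j^{(D')}$. Now set $\lambda=(1-\alpha)/4C_0$, and choose $J$ such that $(C_1+\lambda C_0)C_2\leq\theta\lambda J$. The lemma follows from \eqref{eq:two}, \eqref{eq:crude} and \eqref{eq:sharp}.
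\end{proof}

Let $r_0=\lfloor M^{1/4}\rfloor$, and define the non-increasing function
\[
\Theta(r)=\sup\big\{\E|m_i^{A\cup F}-m_i^A|:\ \dist(i,F)\geq r\big\},
\]
where the supremum runs over all $L$, $i$, $A$ and $F$.

\begin{cor}\label{cor:initial}
We have $\Theta(r_0)\leq Ce^{-cr_0}$. Moreover, for $|D|\leq1$ and distinct $i,k\notin D$,
\begin{equation}\label{eq:short}
\E\big(m_{ik}^{(D)}\big)^2\leq CM^{-1}\theta^{\dist(i,k)}+C\theta^{r_0}.
\end{equation}
\end{cor}

\begin{proof}
For the first bound, iterate Lemma \ref{lm:contraction} $\lfloor r_0-\ell-1\rfloor$ times. For the second, take $F=\{k\}$. Since $m_i^{\{k\}}-m_i=(\sigma_k-m_k)m_{ik}/(1-m_k^2)$, the left side of \eqref{eq:short} is at most $u_i^{(D)}$. We iterate $r_0$ times, stopping whenever the site $k$ is reached. This gives $u_i^{(D)}\leq C\sum_{n\geq1}\theta^n(S^n)_{ik}+C\theta^{r_0}$. Finally, $(S^n)_{ik}\leq C/M$, and $(S^n)_{ik}=0$ for $n<\dist(i,k)$.
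\end{proof}

\section{Decay at All Distances}\label{sec:scales}

In this section $r\geq r_0$ is an integer, so that $M\leq r^5$. In expressions $r^C$, the exponent depends only on $d$. An $r$-cube $Q$ is a cube of side $rW$, and $Q^+,Q^{++}$ are the concentric cubes of sides $3rW$ and $7rW$. We first approximate the conditional laws on $Q$ by kernels that are local in both the spins and the disorder.

\begin{lemma}\label{lm:kernel}
Let $L,R\geq10r$ and $\eta=R^d\Theta(r)+R^{-1/2}\mathbf 1_{L>R}$. For every $r$-cube $Q$ and $B\subset Q^+$, there is a probability kernel $P(\cdot\,|\,\omega,\sigma_B)$ on $\{-1,1\}^Q$ such that
\[
\phi=\big\|\mu_{B\cup(Q^+)^c}|_Q-P(\cdot\,|\,\omega,\sigma_B)\big\|_1
\]
is a function of $(\tilde\omega_e)_{e\subset Q^{++}}$. There is also a function $\psi\geq0$ of the same variables such that
\begin{equation}\label{eq:flat}
\nu(\psi)\leq r^C\eta^{1/4},\qquad
\phi(\omega')\leq\psi(\omega)+r^C\sum_{e\subset Q^{++}}(\omega_e'-\omega_e)^2\quad\text{for all }\omega,\omega'.
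\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $L\leq R$. Let $\bar\mu$ be the average of $\mu|_{Q^+}$ over all $\omega_e$ with $e\not\subset Q^{++}$, and let $P$ be the law of $\sigma_Q$ given $\sigma_B$ under $\bar\mu$. Then $\phi$ is local and gauge invariant. Revealing the spins of $Q$ one at a time shows that
\[
\E\big\|\mu_{B\cup(Q^+)^c}|_Q-\mu_B|_Q\big\|_1\leq|Q|\,\Theta(r).
\]
By the Gaussian Poincar\'e inequality in $L^1$,
\[
\E\big\|\mu_B|_Q-P\big\|_1\leq2\,\E\big\|\mu|_{Q^+}-\bar\mu\big\|_1\leq C\sum_{e\not\subset Q^{++}}\kappa_e\,\E\big|\mu_{Q^+}(\sigma_e)-\mu(\sigma_e)\big|\leq r^CR^d\Theta(r).
\]
Thus $\nu(\phi)\leq r^C\eta$.

In the gauge $\sigma=\mathbf 1$, write $\phi=\|V(\omega)\|_1$, where $V$ is the difference of the two probability vectors. Every Gibbs probability $x$ satisfies $|\partial_ex|+|\partial_e\partial_{e'}x|\leq Cx$, and bounds of this form are preserved by averages and quotients. Hence all first and second partial derivatives of $V$ are bounded by $C$ in $\ell^1$.

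If $L>R$, we use the kernel built on the torus of side $RW$. Embed a box of side $(R-2)W$ in both tori. In either case, the interaction across its boundary has expected supremum norm at most $r^CR^{d-1}$. So the law of $\tilde\omega$ in the box has relative entropy at most $r^CR^{d-1}$ with respect to the law for free boundary conditions. The average of the translates of $\phi$ that fit in the box is $r^CR^{-d/2}$-Lipschitz. By \eqref{eq:T2} and translation invariance, the means of $\phi$ on the two tori differ by at most $r^CR^{-1/2}$. So again $\nu(\phi)\leq r^C\eta$.

We may assume that $\eta\leq1$, since otherwise $\psi=2$ will do. Set $\psi=\|V\|_1+\sum_e\|\partial_eV\|_1$. The pointwise bound in \eqref{eq:flat} follows from Taylor's formula if the sum of squares is at most one, and from $\phi\leq2$ otherwise. By \eqref{eq:nu}, shifting one coordinate by $\delta\leq1$ changes $\nu$ by a density that is bounded in $L^2(\nu)$. Comparing $\partial_eV$ with a difference quotient, we get $\nu(\|\partial_eV\|_1)\leq C\delta^{-1}\nu(\phi)^{1/2}+C\delta$. The choice $\delta=\eta^{1/4}$ completes the proof.
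\end{proof}

Tile a neighborhood of a given site by $r$-cubes. The shell $\Sigma_k$, $k\geq1$, is the union of the cubes at $\ell^\infty$ grid distance $2k$ from the central one. It separates its inside from its outside. Order its cubes by their $2^d$ parity classes, and arbitrarily within a class. Given a set $A$, apply Lemma \ref{lm:kernel} to each cube $Q\subset\Sigma_k$, taking for $B$ the sites of $Q^+$ that lie in $A$ or in an earlier cube of $\Sigma_k$. Let $\Phi_k$ and $\Psi_k$ be the sums of the resulting functions $\phi$ and $\psi$. The cubes $Q^{++}$ have bounded overlap, so for any collection of shells,
\begin{equation}\label{eq:sumflat}
\sum_k\Phi_k(\omega')\leq\sum_k\Psi_k(\omega)+r^C|\omega'-\omega|^2 .
\end{equation}

\begin{lemma}\label{lm:coupling}
Fix $\omega$. Let $\pi^1,\pi^2$ be probability measures that give the same fixed values to $\sigma_A$ and are Gibbs measures in $Q^+\setminus A$ for each cube $Q\subset\Sigma_k$. Their restrictions to $\Sigma_k$ can be coupled so that the expected number of cubes on which they differ is at most $C\pi^1(\Phi_k)+C\pi^2(\Phi_k)$.
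\end{lemma}

\begin{proof}
Reveal the cubes in order, using an optimal coupling of the two conditional laws at each step. Each conditional law on $Q$ is an average of the measures $\mu_{B\cup(Q^+)^c}|_Q$. Its distance from $P(\cdot\,|\,\omega,\sigma_B)$ is thus at most the conditional mean of $\phi$. Hence the probability that the configurations differ on $Q$ but agree on all earlier adjacent cubes is at most $\pi^1(\phi)+\pi^2(\phi)$. Adjacent cubes belong to different classes, so every disagreement lies within $2^d$ steps of a disagreement of this kind.
\end{proof}

\begin{prop}\label{prop:Theta}
There is $\gamma\in(0,1/2)$ such that $\Theta(r)\leq C\exp(-r^{2\gamma})$ for all $r\geq r_0$.
\end{prop}

\begin{proof}
Let $b$ be a large constant depending on $d$. For an integer $s>r_0^b$, set $r=\lceil s^{1/b}\rceil$. We claim that
\begin{equation}\label{eq:step}
\Theta(r)\leq r^{-15bd^2}\quad\Longrightarrow\quad\Theta(s)\leq\exp(-s^{1/3}).
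\end{equation}
By Corollary \ref{cor:initial} and monotonicity, $\Theta(r)\leq Ce^{-cr_0}\leq r^{-15bd^2}$ for $r_0\leq r\leq r_0^b$. Induction then gives $\Theta(s)\leq\exp(-s^{1/3})$ for all $s>r_0^b$, and the proposition follows with $\gamma=1/4b$.

To prove \eqref{eq:step}, fix $A$ and a non-empty $F$ with $\dist(i,F)\geq s$. Consider the first $n=\lfloor s/3r\rfloor$ shells around $i$, and use Lemma \ref{lm:kernel} with $R=s^{10d}$. Then $\eta\leq2s^{-5d}$, so $\nu(\sum_k\Psi_k)\leq r^Cs^{-d/4}\leq1$ if $b$ is large. The set $\{\sum_k\Psi_k\leq2\}$ therefore has measure at least $1/2$. By \eqref{eq:sumflat} and concentration,
\begin{equation}\label{eq:moments}
\Big\|\sum_k\Phi_k\Big\|_{L^p(\PP)}\leq r^Cp\qquad(p\geq1).
\end{equation}
Let $\zeta_k$ be the conditional expectation of $\Phi_k$ given $\omega$ and the spins in $A\cup F\cup\bigcup_{l>k}\Sigma_l$. These $\sigma$-fields are nested. For non-negative summands, the convexity inequality of Burkholder, Davis and Gundy \cite{BDG,Gar} states that $\|\sum_k\zeta_k\|_p\leq p\|\sum_k\Phi_k\|_p$. Together with \eqref{eq:moments} and Markov's inequality, it gives, for any fixed $c_1>0$,
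\begin{equation}\label{eq:tail}
\PP\Big(\sum_k\zeta_k\geq c_1n\Big)\leq\exp\big(-\sqrt{n/r^C}\big).
\end{equation}

Now construct two configurations $\sigma,\sigma'$, each of which has law $\PP$ jointly with $\omega$. They agree on $A$ and are conditionally independent on $F$. We continue on $\Sigma_n,\Sigma_{n-1},\dots,\Sigma_1$, using Lemma \ref{lm:coupling} each time. As soon as they agree on a whole shell, the Markov property allows us to make them agree inside it. By Jensen's inequality, $\E|m_i^{A\cup F}-m_i^A|$ is at most twice the probability that they differ on every shell.

Given the past, they differ on $\Sigma_k$ with probability at most $C(\zeta_k+\zeta_k')$, where $\zeta_k'$ is evaluated at $\sigma'$. If these numbers sum to at most $n/4$, then at least $n/2$ of them are at most $1/2$. So the probability of differing on every shell is at most $2^{-n/2}$ plus twice the bound \eqref{eq:tail}. For large $b$ this proves \eqref{eq:step}.
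\end{proof}

\section{Proof of Uniqueness and of the TAP Equations}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
On a torus, \eqref{eq:decay} follows from \eqref{eq:short} if $\dist(i,j)\leq r_0$. Otherwise we use $\E m_{ij}^2\leq2\Theta(\lfloor\dist(i,j)\rfloor)$ and Proposition \ref{prop:Theta}. In both cases the factor $M^{-1}$ can be extracted because $M\leq r_0^5$.

We turn to uniqueness. Now $W$ is fixed and $n\to\infty$. Let $\Lambda_l$ be the box of radius $2^{-l}nW$ around the origin, for $0\leq l\leq2d$. Embed $\Lambda_0$ and its interaction neighborhood in the torus with $L=3n$, whose Gibbs measure is $\mu$. Let $\mu'$ be the Gibbs measure in $\Lambda_0$ with a boundary condition that is an arbitrary measurable function of the disorder. Set
\[
\mathcal H_l=\E\KL\big(\mu'|_{\Lambda_l}\,\big|\,\mu|_{\Lambda_l}\big).
\]
Comparing both measures with free boundary conditions gives $\mathcal H_0\leq CM^2n^{d-1}$. We will show that, uniformly in the boundary condition,
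\begin{equation}\label{eq:entropy}
\mathcal H_{l+1}\leq n^{-1/2}\,\mathcal H_l+o(1).
\end{equation}

Take $r=\lceil n^\delta\rceil$ with a small $\delta=\delta(d)$, and $A=\emptyset$, $R=L$. By Proposition \ref{prop:Theta}, the number $\eta$ in Lemma \ref{lm:kernel} is $O(n^{-\infty})$, that is, smaller than every power of $1/n$. There are at least $cn/r$ shells that surround $\Lambda_{l+1}$ and whose cubes satisfy $Q^{++}\subset\Lambda_l$. When $\sigma$ is drawn from $\mu'$, the law of $(\tilde\omega_e)_{e\subset\Lambda_l}$ has relative entropy at most $\mathcal H_l$ with respect to the marginal of $\nu$. By \eqref{eq:T2} and \eqref{eq:sumflat}, one of these shells satisfies
\[
\E\big[\mu'(\Phi_k)+\mu(\Phi_k)\big]\leq r^Cn^{-1}\mathcal H_l+O(n^{-\infty}).
\]
Couple $\mu'$ and $\mu$ on this shell by Lemma \ref{lm:coupling}. If two configurations on $\Sigma_k$ differ on $N$ cubes, the Hamiltonians that they induce inside differ by at most $r^CN\max_e|\omega_e|$. The relative entropy of the two induced Gibbs measures is at most twice that. Relative entropy is jointly convex, and the event $\max_e|\omega_e|>r$ contributes $O(n^{-\infty})$. We conclude that $\mathcal H_{l+1}\leq r^Cn^{-1}\mathcal H_l+O(n^{-\infty})$, which gives \eqref{eq:entropy} for small $\delta$.

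Applying \eqref{eq:entropy} $2d$ times, we find $\mathcal H_{2d}\to0$. Fix a finite set $U$, and choose the boundary condition that maximizes $\|\mu'|_U-\mu|_U\|_1$. By Pinsker's inequality, this maximum tends to zero in expectation. Every Gibbs state on $\ZZ^d$ is a mixture of the measures $\mu'$, so almost surely all Gibbs states agree on every finite set. Existence follows from compactness. The same argument shows that the torus marginals converge in probability to those of the unique state, so \eqref{eq:decay} passes to $\ZZ^d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:TAP}]
Apply Lemma \ref{lm:wick} to $\rho=\mu^{(i)}$ and its mean. Since $m_i=\rho(\sinh Y_i)/\rho(\cosh Y_i)$, we have $|m_i-\tanh Y_i(m^{(i)})|\leq C(|r_+|+|r_-|)$. The mean square error is therefore at most
\[
C\,\E\cV_i(\mu^{(i)})=C\sum_{j,k}S_{ij}S_{ik}\,\E\big(m_{jk}^{(i)}\big)^2\leq\frac CM
\]
by \eqref{eq:short}. The measure $\mu^{(i)}$ has density proportional to $1/\cosh Y_i$ with respect to $\mu$. Hence the bound involves only local marginals, and it passes to $\ZZ^d$.
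\end{proof}

\section{Overlap Concentration}\label{sec:conc}

We use the following facts about the SK model with coupling variance $t/N$ and field variance $v$. Its free energy converges to the Parisi formula $\mathcal P(t,v)$, and
\begin{equation}\label{eq:parisi}
\partial_v\mathcal P=\frac12\Big(1-\int x\,\zeta(dx)\Big),\qquad\partial_t\mathcal P=\frac14\Big(1-\int x^2\,\zeta(dx)\Big),
\end{equation}
where $\zeta$ is the Parisi measure; see \cite{Tal} and \cite[Chapter 3]{Pan}. By Chen's theorem \cite{Chen}, $\zeta=\delta_q$ if $\alpha\leq1$, and $\zeta$ is not a point mass if $\alpha>1$. The next lemma is essentially due to Franz and Toninelli \cite{FT1,FT2}.

\begin{lemma}\label{lm:kac}
As $W\to\infty$, uniformly in $L$, the following holds under $\E\mu^{\otimes2}$. If $\alpha<1$, then $(\sigma^1,\sigma^2)_i\to q$ in $L^2$. If $\alpha>1$, the variance of $(\sigma^1,\sigma^2)_i$ stays bounded away from zero.
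\end{lemma}

\begin{proof}
Let $\tau_i=\sigma_i^1\sigma_i^2$, and let $\mathcal F(S)$ be the expected free energy per site for a symmetric profile $S$ with unit row sums. Along the segment from $S$ to another such profile $S'$, Gaussian integration by parts shows that $\mathcal F$ has derivative $-\frac{t}{4|\Lambda|}\E\mu^{\otimes2}[\tau\cdot(S'-S)\tau]$.

Let $\Pi_0$ be the projection onto constants. Let $\Pi$ be the projection onto vectors that are constant on each box of a partition of $\Lambda$ into boxes with sides between $\sqrt W$ and $2\sqrt W$. Positive definiteness gives $\Pi_0\leq S$. Uniform continuity of $f$ gives $\|S-\Pi S\Pi\|\to0$, so $S\leq\Pi+o(1)$. Therefore $\mathcal F(\Pi)-o(1)\leq\mathcal F(S)\leq\mathcal F(\Pi_0)$. Both bounds are averages of SK free energies, so $\mathcal F(S)\to\mathcal P$.

By convexity in $\sqrt t$ and in $\sqrt v$, the derivatives converge to \eqref{eq:parisi}. Let $\bar q$ be the mean of $\zeta$ and $\bar\tau=\tau-\bar q$. We obtain $\E\mu^{\otimes2}(\bar\tau_i)\to0$ and $\E\mu^{\otimes2}(\bar\tau_i(S\bar\tau)_i)\to\Var\zeta$. Both claims now follow from translation invariance and $|S\bar\tau|^2\leq\bar\tau\cdot S\bar\tau\leq|\bar\tau||S\bar\tau|$.
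\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unstable}]
Let $O(\tau)=(\sigma,\tau)_0$, where $\sigma$ is the sampled configuration. By \eqref{eq:nu} and Pr\'ekopa's theorem, the function $\lambda\mapsto\E[1/\mu(e^{\lambda O})]$ is log-concave. Its second logarithmic derivative at zero shows that $\Var_\PP\mu(O)\leq\E\Var_\mu O$. Lemma \ref{lm:kac} thus gives $\E\Var_\mu O\geq c$. By \eqref{eq:HS}, we conclude that $c^2\leq\E\cV_0(\mu)\leq C\chi/M$.
\end{proof}

From now on $\alpha<1$. Lemma \ref{lm:kac} implies that $\cV_i(\mu)\to0$, $|m|_i^2\to q$ and $(m,\sigma)_i\to q$ in probability. To pass from these qualitative statements to exponential bounds, we approximate $m^A$ by Lipschitz functions of the disorder.

Fix $A$. An \emph{estimator} is a map $a=a(\omega,\sigma_A)\in[-1,1]^\Lambda$ with two properties. First, each $a_i\sigma_i$ is gauge invariant. Second, there are constants $k,C$ such that, for every cell $\Gamma$,
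\begin{equation}\label{eq:lip}
\|a(\omega,\sigma_A)-a(\omega',\sigma_A)\|_{\ell^2(\Gamma)}\leq C\sqrt M\,\|G-G'\|_{\rm op}+C\|h-h'\|_{\ell^2}.
\end{equation}
Here $G=(g_{ij})$ and $h$ are restricted to the sites within distance $k$ of $\Gamma$. The right side is at most $C|\omega-\omega'|$. Hence, for estimators $a,a'$, the gauge invariant functions $(a,\sigma)_i$ and $(a,a')_i$ are $CM^{-1/2}$-Lipschitz. They deviate from their means by a fixed amount with probability at most $e^{-cM}$.

The next lemma provides one step of the TAP iteration. The Onsager term is not computed, but is written as a Gaussian divergence.

\begin{lemma}\label{lm:onsager}
For every estimator $a$ and $\eps>0$, there is an estimator $\hat a$ with $\hat a_j=\sigma_j$ on $A$ and the following property. For $j\notin A$ there are vectors $b^j(\omega,\sigma_A)\in[-1,1]^\Lambda$ that do not depend on the $j$-th row and satisfy, for all $i$ and large $W$,
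\[
\sum_{j\notin A}S_{ij}\,\E\Big[\big|\hat a_j-\tanh Y_j(b^j)\big|+|b^j-a|_j\Big]\leq\eps .
\]
\end{lemma}

\begin{proof}
Let $G'$ be an independent copy of $G$, and let $\E_{G'}$ denote the average over it. For $\eta>0$, set
\[
u=\E_{G'}\,a(G+\eta G',h,\sigma_A),\qquad o=\eta^{-1}\E_{G'}\,G'a(G+\eta G',h,\sigma_A).
\]
The rows of $G$ indexed by one cell form a matrix whose norm has bounded mean and exceeds a suitable constant with probability at most $e^{-cM}$. Thus $u$ and $o$ satisfy \eqref{eq:lip}, and $|u-a|_j\leq C\eta$. For $j\notin A$, put $\hat a_j=\tanh(h_j+(Gu)_j-o_j)$. In this formula, we scale the rows of each cell down to the above norm bound whenever they exceed it. Then $\hat a$ is an estimator, and the scaling has a negligible effect on expectations.

Let $b^j=\E_ju$, with $\sigma_A$ held fixed. Integration by parts gives $o_j=\sum_{k\neq j}tS_{jk}\,\partial u_k/\partial g_{jk}$. So $h_j+(Gu)_j-o_j-Y_j(b^j)$ is the Gaussian divergence, in the $j$-th row, of the vector field with components $\sqrt{tS_{jk}}\,(u_k-b^j_k)$. The second moment of the divergence of a field $V$ is at most $\E|V|^2+\E\|\nabla V\|_{\rm HS}^2$. Together with the Poincar\'e inequality, this yields
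\[
\E_j\big(h_j+(Gu)_j-o_j-Y_j(b^j)\big)^2+\E_j|u-b^j|_j^2\leq C\,\E_jT_j,\qquad T_j=\sum_kS_{jk}\sum_{e\ni j}(\partial_eu_k)^2 .
\]
The restriction of $u$ to a cell is $C$-Lipschitz in $\omega$ with values in $\mathbb{R}^M$. Hence $\sum_{j\in\Gamma}T_j\leq C$ pointwise, for every cell $\Gamma$, and $\sum_jS_{ij}\E T_j\leq C/M$.

Under $\PP^{(j)}$, the $j$-th row is independent of $\sigma_A$. On the variables other than $\sigma_j$,
\begin{equation}\label{eq:density}
\frac{d\PP}{d\PP^{(j)}}=\frac{\cosh Y_j(\sigma)}{\mu^{(j)}(\cosh Y_j)},
\end{equation}
and this density and its inverse have bounded moments of all orders. We can therefore pass from $\PP$ to $\PP^{(j)}$ and back by the Cauchy--Schwarz inequality. The sum in the lemma is thus at most $C\eta+o(1)$.
\end{proof}

\begin{lemma}\label{lm:estimator}
For every $\eps>0$ there are $\delta,\ell>0$ such that, for large $W$ and every $A$, some estimator $a$ satisfies, for all $i$,
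\begin{equation}\label{eq:consistent}
\E|(a,\sigma-a)_i|+\E|(a,m)_i-q|\leq\eps
\end{equation}
and
\begin{equation}\label{eq:optimal}
\E|m^{A'}-a|_i^2\leq\eps
\end{equation}
for all $A'\supset A$ such that $A'\setminus A$ has at most $\delta M$ sites within distance $\ell$ of $i$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lm:onsager} a bounded number of times, choosing the accuracy at each step much smaller than the accuracy wanted at the next. Accordingly, $\approx$ means that the difference tends to zero in probability as first $W\to\infty$ and then the accuracies tend to zero. The site $j$ is drawn from $(S_{ij})_j$. By \eqref{eq:density}, this notion is the same under $\PP$ and $\PP^{(j)}$.

We record how removing a site affects a concentrated measure. Let $j\notin B$ and $\cV_j(\mu_B)\approx0$. The measure $\mu_B^{(j)}$ has a density $\varphi$ with respect to $\mu_B$ that is bounded by the tight quantity $\mu^{(j)}_B(\cosh Y_j)$. With $\xi=\sigma-m^B$, the squared distance between the two means is $\mu_B^{\otimes 2}[\varphi^1\varphi^2(\xi^1,\xi^2)_j]+O(M^{-1})\approx0$. In the same way $\cV_j(\mu_B^{(j)})\approx0$. Writing $\bar m^B=m^{B,(j)}$, we obtain from Lemma \ref{lm:wick}
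\begin{equation}\label{eq:remove}
\begin{gathered}
|m^B-\bar m^B|_j\approx0,\qquad m_j^B\approx\tanh Y_j(\bar m^B),\\
\mu_B^{(j)}(\cosh Y_j)\approx e^{t(1-|\bar m^B|_j^2)/2}\cosh Y_j(\bar m^B).
\end{gathered}
\end{equation}
By Lemma \ref{lm:kac}, this applies to $B=\emptyset$.

\emph{Step 1: no spins revealed.} We construct an estimator $a^0$ for $A=\emptyset$ with $\max_i\E|a^0-m|_i^2$ arbitrarily small. Start from $a_i=\tanh(h_i\sqrt{(v+tq)/v})$, for which $|a|_i^2\approx q$. Suppose that $|a|_i^2\approx q$ for all $i$. Then $Y_j(b^j)$ and $Y_j(\bar m)$ both have conditional variance $\approx v+tq$. So $\E|\hat a|_i^2\approx q$, and $|\hat a|_i^2\approx q$ by concentration. For jointly Gaussian centered $y,y'$ of variance $v+tq$, the Hermite expansion and the inequality $1-x^n\leq n(1-x)$ on $[-1,1]$ give
\[
\E(\tanh y-\tanh y')^2\leq\E\sech^4y\;\E(y-y')^2 .
\]
By \eqref{eq:remove}, each step therefore multiplies $\max_i\E|a-m|_i^2$ by at most $\alpha$, up to an arbitrarily small error. Finitely many steps produce $a^0$.

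\emph{Step 2: general $A$.} We prove by induction on $k$ that, for every $\eps$, the lemma holds with $4\alpha^k+\eps$ on the right of \eqref{eq:optimal}. For $k=0$, take $a=a^0$. Let $a$ be the estimator at stage $k$, with parameters $\delta,\ell$, where $\delta$ may be taken as small as we like. We check that $\hat a$ works at stage $k+1$, with parameters $\delta/2$ and $\ell+1$.

By Jensen's inequality, enlarging $A'$ can only increase the left side of \eqref{eq:optimal}. We use this freedom to apply the pinning lemma. Let $j_0,j_1,\dots$ be independent uniform sites within distance $2$ of $i$. The chain rule gives
\[
\sum_{n\leq\sqrt M}I(\sigma_{j_0};\sigma_{j_n}\,|\,\omega,\sigma_{A'},\sigma_{j_1},\dots,\sigma_{j_{n-1}})\leq\log2 .
\]
By Pinsker's inequality, after adding at most $\sqrt M$ suitable sites to $A'$, we have $\E\cV_j(\mu_{A'})\leq CM^{-1/2}$ for all $j$ within distance $1$ of $i$.

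Let $j\notin A'$, and abbreviate $m'=m^{A'}$ and $\bar m'=\bar m^{A'}$. We know that $(m,\sigma)_j\approx|m|_j^2\approx(a,m)_j\approx q$ and $(a,\sigma)_j\approx|a|_j^2$. Conditioning on $(\omega,\sigma_{A'})$ allows us to replace $\sigma$ by $m'$ in these relations. Also $(m',\sigma)_j\approx|m'|_j^2$, by \eqref{eq:HS}. In view of \eqref{eq:remove} and Lemma \ref{lm:onsager}, the covariance of
\[
Y_j(\bar m),\quad Y_j(b^j),\quad Y_j(\bar m'),\quad Y_j(\sigma)
\]
under $\E_j$ is therefore close to that of a Brownian motion $B$ at times $s_0\leq s_1\leq s_2\leq s_3$, where
\[
s_0=v+tq,\qquad s_2-s_1\approx t|\bar m'-b^j|_j^2,\qquad s_3=v+t .
\]
To pass from $\PP^{(j)}$ to $\PP$, we sum over $\sigma_j=\pm1$ with the weight
\[
\frac{e^{\sigma_jY_j(\sigma)}}{2\mu^{(j)}(\cosh Y_j)}\approx\frac{e^{\sigma_jB_{s_3}-(s_3-s_0)/2}}{2\cosh B_{s_0}} .
\]
Both sides have bounded moments, and the right side defines a probability measure $\E^*$. Under $\E^*$, for $s\geq s_0$, the conditional mean of $\sigma_j$ given $(B_{s'})_{s'\leq s}$ is $\tanh B_s$. This is a martingale with quadratic variation $\sech^4B_s\,ds$. By H\"older's inequality,
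\[
\E^*\sech^4B_s=e^{-(s-s_0)/2}\,\E\sech^3B_s\sech B_{s_0}\leq\alpha/t .
\]
Hence $\E^*(\tanh B_{s_2}-\tanh B_{s_1})^2\leq\alpha(s_2-s_1)/t$. The sites of $A$ contribute nothing to $|m'-\hat a|_i^2$, and those of $A'\setminus A$ contribute at most $C\delta$. So, up to an arbitrarily small error,
\[
\E|m'-\hat a|_i^2\leq\alpha\sum_jS_{ij}\,\E|m'-a|_j^2 .
\]
This is the induction step for \eqref{eq:optimal}.

The same computation without $m'$ applies to all $j\notin A$. It shows that $\E\hat a_j(\sigma_j-\hat a_j)\approx0$ and $\E m_j(\sigma_j-\hat a_j)\approx0$, and both relations are trivial on $A$. Thus $\E(\hat a,\sigma-\hat a)_i\approx0$ and $\E(\hat a,m)_i\approx q$. The first variable is concentrated. So is the second, because $m$ can be replaced by an estimator from Step 1. This gives \eqref{eq:consistent}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conc}]
Suppose first that $D=\emptyset$. Let $\lambda>0$ be small, and take $a$, $\delta\leq1/2$ and $\ell_0$ from Lemma \ref{lm:estimator} with accuracy $\lambda^2$. Set $\ell=\ell_0+3$, and let $A^*$ be the union of $A_1$ and all sites at distance more than $\ell$ from $i$. Let $\pi$ be the product measure with means $(1-\lambda)a_j$.

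Split each of the at most $3^d$ cells that meet the support of $(S_{ij})_j$ into groups $U$ of between $\delta M/8$ and $\delta M/2$ sites. Define
\[
\Xi_U=\log\frac{\mu_{A^*}(\sigma_U)}{\pi(\sigma_U)},\qquad \E\,\Xi_U\geq0 .
\]
The relative entropy between spins of means $x$ and $(1-\lambda)a_j$ is at most $2(x-a_j)^2/\lambda+2\lambda$. Choose the groups, and an order within each group, uniformly at random, and expand $\E\,\Xi_U$ by the chain rule. At each step, the next site is uniform among at least half of its cell, and the conditioning set is admissible in \eqref{eq:optimal} for all centers within distance $3$ of $i$. So each step contributes at most $C\lambda$ on average, with $C=C(d)$. We fix a partition with $\sum_U\E\,\Xi_U\leq C\lambda M$, and put $x_U=\E\,\Xi_U+\lambda|U|$.

The measure $\mu_{A^*}$ depends only on the disorder within distance $\ell+1$ of $i$. Hence $\Xi_U$ is gauge invariant and $C_\lambda\sqrt M$-Lipschitz, so that $\PP(\Xi_U>x_U)\leq e^{-cM}$. On $\{\Xi_U\leq x_U\}$, we have $\mu_{A^*}(\sigma_U)\leq e^{x_U}\pi(\sigma_U)$. By Hoeffding's inequality, for every $b\in[-1,1]^\Lambda$,
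\[
\mu_{A^*}\Big(\Xi_U\leq x_U,\ \Big|\sum_{j\in U}b_j\big(\sigma_j-(1-\lambda)a_j\big)\Big|>2\sqrt{|U|x_U}\Big)\leq2e^{-x_U}\leq e^{-cM}.
\]
We sum over the groups, using $S_{ij}\leq C/M$ and $\sum_Ux_U\leq C\lambda M$. Since $a$ depends only on $(\omega,\sigma_A)$, we can then average over the spins in $A^*\setminus A_1$. This gives
\begin{equation}\label{eq:linear}
\E\sup_{b\in[-1,1]^\Lambda}\mu_{A_1}\Big(|(b,\sigma-a)_i|>C\sqrt\lambda\Big)\leq e^{-cM},
\end{equation}
with $C$ independent of $\lambda$. The same bound holds for $A_2$. Now write
\[
(\sigma^1,\sigma^2)_i=|a|_i^2+(\sigma^2,\sigma^1-a)_i+(a,\sigma^2-a)_i .
\]
The last two terms are controlled by \eqref{eq:linear}, and the first concentrates exponentially around $p=\E|a|_i^2$. Since $|a|_i^2\geq2(a,m)_i-|m|_i^2$, the bound \eqref{eq:consistent} gives $p\geq q-C\lambda$. If $A=\emptyset$, then \eqref{eq:optimal} gives $|p-q|\leq C\lambda$, and we may replace $p$ by $q$. Taking $\lambda$ small proves the proposition for $D=\emptyset$.

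For general $D$, apply this result with accuracy $\eps/2$, and let $\Delta=\sum_{e\cap D\neq\emptyset}\kappa_e|\omega_e|$. Removing $D$ changes the overlap by $O(|D|/M)$. It changes each of the three Gibbs probabilities involved, conditional or not, by a factor of at most $e^{2\Delta}$. We have $\E\Delta\leq C|D|\sqrt M=o(M)$, and $\Delta$ is $C\sqrt{|D|}$-Lipschitz. Hence $\PP(\Delta>c'M)\leq e^{-M}$ for any fixed $c'>0$ and large $W$. Choosing $c'$ small completes the proof.
\end{proof}

\end{document}
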